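\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\syst}{syst}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\per}{per}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The injectivity radius of random complex submanifolds:\\ law and large deviations}
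\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any $n\geq 2$, we prove that the injectivity radius of a random degree $d$ complex hypersurface of $\C P^n$ is at least $t$ with probability $\exp(-(c+o(1))d^{n+2}t^4)$, in the whole range $0<t\ll d^{-1/2}$. This gives the typical size $d^{-(n+2)/4}$, the limit law and both tails, down to probabilities exponentially small in $d^n$. The same formula holds for the curvature radius and the middle-dimensional systole, and in any codimension in any complex projective manifold. The constant $c$ is an average over affine quadrics. Independently, we prove that the other systoles are bounded below uniformly in $d$, and that in the case of curves the systole is always at most $Cd^{-1/2}$, which removes the logarithm from the bound given by Gromov's inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

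The degree of a smooth hypersurface of $\C P^n$ determines its topology, but not the metric that it inherits from the ambient space: near a singular hypersurface, this metric has thin and strongly curved necks. Ancona and Gayet~\cite{AG} proved that the necks of a random hypersurface are at worst polynomially thin, and asked for the laws of its metric invariants. We determine these laws for the injectivity radius, the systole and the maximal curvature, including their far tails.

\subsection{Complex planar curves}

We first state the results for $n=2$. Let $\mu_d$ be the law of
$$P=\sum_{i+j+k=d}\frac{a_{ijk}}{\sqrt{i!j!k!}}X_0^iX_1^jX_2^k,$$
where the $a_{ijk}$ are independent standard complex Gaussians. The curve $Z(P)\subset\C P^2$ carries the restriction of the Fubini--Study metric, normalized so that lines have area $1$. Denote by $\per(b)$ the perimeter of the ellipse with semi-axes $1$ and $b$.

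\begin{theorem}\label{S2}
For any positive sequence $(t_d)_d$ such that $t_d\sqrt d\to0$,
$$\log\mu_d\left[\syst(Z(P))\geq t_d\right]\sim-c_{\syst}\,d^4t_d^4,\qquad
c_{\syst}=240\pi^2\int_0^1\frac{\theta^2(1-\theta)\,d\theta}{(1+\theta)^6\per(\theta^{1/4})^4}.$$
Moreover, there exists $C$ such that every smooth plane curve of large degree $d$ has systole at most $C/\sqrt d$.
\end{theorem}

In particular the systole is typically of order $1/d$. It was known to be larger than $d^{-4}$ with probability tending to one~\cite{AG}, and smaller than $d^{-1/2}$ with probability bounded below~\cite{Gayet}. The last assertion shows that the range of the first one is optimal. Gromov's inequality for surfaces~\cite{Gromov} gives the weaker bound $Cd^{-1/2}\log d$.

For Weil--Petersson random hyperbolic surfaces of large genus, Mirzakhani~\cite{Mirz} proved that the systole is less than a small $x$ with probability of order $x^2$, and Mirzakhani and Petri~\cite{MP} found its limit law. For plane curves, $d\cdot\syst$ is less than $x$ with probability of order $x^4$.

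Our second result concerns the Gaussian curvature $K$.

\begin{theorem}\label{K2}
For any sequence $(T_d)_d$ such that $T_d/d\to+\infty$,
$$\log\mu_d\Big[\sup_{Z(P)}|K|\leq T_d\Big]\sim-147\pi^2\,\frac{d^4}{T_d^2}.$$
\end{theorem}

Hence $\sup|K|$ is typically of order $d^2$, to be compared with the bound $d^5$ of~\cite{AG}. The range is again optimal, since $\sup|K|\geq 2\pi(d-3)$ by the Gauss--Bonnet formula.

\subsection{The general K\"ahler setting}

Let $X$ be a connected complex projective manifold of dimension $n\geq2$, and $(L,h)$ a Hermitian holomorphic line bundle whose Chern form $\omega$ is positive. Let $g_\omega=\omega(\cdot,i\cdot)$. Let $(E,h_E)$ be a Hermitian holomorphic vector bundle of rank $r$, with $1\leq r\leq n-1$, and set
$$m=n-r.$$
We denote by $\mu_d$ the standard Gaussian measure on $H^0(X,E\otimes L^d)$ for the $L^2$ product defined by $h_d=h_E\otimes h^d$ and $\omega^n/n!$. For $d$ large, almost every section $s$ is \emph{transverse}, that is, $\nabla s$ is onto along $Z(s)=s^{-1}(0)$. Then $Z(s)$ is a complex manifold of dimension $m$, which we equip with the restriction of $g_\omega$.

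For a point $y$ of a complete Riemannian manifold $Y$, consider the following lengths:
\begin{itemize}
\item the injectivity radius $\inj(Y,y)$;
\item the curvature radius $\curv(Y,y)=(\max|K|)^{-1/2}$, where the maximum is over the sectional curvatures at $y$;
\item $\syst_k(Y,y)=\frac12\inf\diam(\operatorname{supp}\gamma\cup\{y\})$, where $\gamma$ runs over the $k$-cycles which are non-zero in $H_k(Y,\R)$;
\item $\syst(Y,y)$, the infimum of the lengths of the non-contractible loops through $y$.
\end{itemize}
If $\rho$ is one of them, we set $\rho(Y)=\inf_y\rho(Y,y)$. These are the invariants studied in~\cite{AG}. For an invertible complex symmetric matrix $H$ of size $m+1$, let
$$Q_H=\{z\in\C^{m+1},\ z^THz=1\},$$
with the metric induced by the Euclidean one. Let $G$ be the random symmetric matrix of size $m+1$ whose entries $G_{ij}$, $i\leq j$, are independent centered complex Gaussians with $\Ee|G_{ij}|^2=1+\delta_{ij}$. Define
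\begin{equation}\label{constant}
c_\rho=r\binom{n+1}{r}\Big(\int_X\omega^n\Big)\frac{\pi^2}{4(m+2)!}\,\Ee\left[\frac{|\det G|^2}{\rho(Q_G)^4}\right].
\end{equation}

\begin{theorem}\label{main}
In the setting above, let $\rho$ be $\inj$, $\curv$ or $\syst_m$, or, if $m=1$, $\syst$. Then $0<c_\rho<\infty$, and for any $\eta>0$ there exist $\tau_0>0$ and $d_0$ such that for any $d\geq d_0$ and any $0<t\leq\tau_0/\sqrt d$,
$$\exp\left(-(1+\eta)c_\rho d^{n+2}t^4\right)\leq\mu_d\left[\rho(Z(s))\geq t\right]\leq\exp\left(-(1-\eta)c_\rho d^{n+2}t^4\right).$$
\end{theorem}

Here are three immediate special cases.

\begin{corollary}\label{regimes}
Under the hypotheses of Theorem~\ref{main}:
\begin{enumerate}
\item if $0<t_d=o(d^{-\frac{n+2}4})$, then $\mu_d[\rho(Z(s))<t_d]\sim c_\rho d^{n+2}t_d^4$;
\item for any $x>0$, $\mu_d[\rho(Z(s))\geq xd^{-\frac{n+2}4}]\to e^{-c_\rho x^4}$;
\item the lower and upper limits, as $d\to\infty$, of $-d^{-n}\log\mu_d[\rho(Z(s))\geq\tau/\sqrt d]$ are both equivalent to $c_\rho\tau^4$ as $\tau\to0$.
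\end{enumerate}
\end{corollary}

Thus the injectivity radius is typically of order $d^{-(n+2)/4}$ and the maximal curvature of order $d^{(n+2)/2}$, whatever the codimension. Up to slowly varying factors, the bounds of~\cite{AG} are $d^{-(3n+1)/2}$ and $d^{3(n+1)/2}$. The estimates of~\cite{AG} were applied to the Cheeger constant in~\cite{AGcheeger}, while~\cite{AGcurve,AGcurv} study the curvature at typical points. The second assertion has analogues for zero sets of dimension zero, namely the limit laws for the smallest distance between zeros due to Michelen and Yakir~\cite{MY} and to Feng and Yao~\cite{FY}. Submanifolds with bounded geometry at the scale $d^{-1/2}$ were constructed by Donaldson~\cite{Don} and Auroux~\cite{Aur}. The third assertion measures how rare they are, and its proof does not use their construction.

The bound of~\cite{AG} is the same for all the $k$-systoles. In fact only the middle one can be small, as the first part of the following deterministic statement shows.

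\begin{theorem}\label{deterministic}
There exist $c,C>0$ such that for any large $d$ and any transverse section $s\in H^0(X,E\otimes L^d)$:
\begin{enumerate}
\item $\syst_k(Z(s))\geq c$ for $1\leq k\leq 2m$, $k\neq m$, and $\syst(Z(s))\geq c$ if $m\geq2$;
\item $\curv(Z(s))\leq C/\sqrt d$;
\item if $m=1$, then $2\inj(Z(s))\leq\syst(Z(s))\leq C/\sqrt d$.
\end{enumerate}
\end{theorem}

The first two assertions follow from classical arguments. The third one uses that $Z(s)$ carries unusually large linear systems.

\medskip\noindent
{\bf Open questions.} For fixed $\tau$, we do not prove that the two limits in Corollary~\ref{regimes}(3) coincide. Do they? Is $\inj(Z(s))\leq C/\sqrt d$ also true for $m\geq2$? General bounds on Betti numbers~\cite{Chen} give only $d^{-1/2+o(1)}$.

\medskip\noindent
{\bf Idea of the proofs.} Dilate the lengths by $\sqrt{\pi d}$, so that $t$ becomes a small number $\ep$, and cut $X$ into about $d^n$ cells of unit size. Up to a negligible event, $\rho<\ep$ somewhere in a cell only if $s$ has there a non-degenerate critical point with a value of order $\ep^2$. Near such a point $Z(s)$ is close to a small quadric (Proposition~\ref{blowup}). The Kac--Rice formula then shows that the cell is bad with a probability proportional to $\ep^4$ (Proposition~\ref{cell}).

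It remains to compute the probability that no cell is bad. The expected number of bad cells may be of order $d^n$, so a Poisson approximation is far too crude. Moreover $s$ is analytic, so distinct cells are not independent. We write $s$ as the Bergman projection of a white noise, and in each cell we keep only the nearby noise. The influence of the distant noise is encoded by further bad events, with doubly exponentially small probabilities. The Lov\'asz local lemma then gives the lower bound, and Suen's inequality the upper bound.

\section{Preliminaries}

In Sections 2 and 3, $\rho$ is as in Theorem~\ref{main}, $F=E\otimes L^d$, and all lengths, volumes and norms refer to the metric $g_d=\pi d\,g_\omega$. We set
$$\ep=t\sqrt{\pi d},\qquad V=\vol(X)=\frac{(\pi d)^n}{n!}\int_X\omega^n,$$
and
\begin{equation}\label{kappa}
\kappa=\frac{1}{4\pi^n(r-1)!}\,\frac{n!\,(n+1)!}{(m+1)!\,(m+2)!}\,\Ee\left[\frac{|\det G|^2}{\rho(Q_G)^4}\right],
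\end{equation}
so that $\kappa V\ep^4=c_\rho d^{n+2}t^4$. The positive constants $c,C$ depend only on $X,L,E$ and their metrics, unless other parameters are indicated. A ball of radius $R$ has volume at most $CR^{2n}$.

A statement holds \emph{eventually} if it holds for all $d\geq d_0$ and all $\ep\leq\ep_0$, where $d_0$ and $\ep_0$ may depend on the parameters already fixed, but not on points or subsets of $X$. The symbols $o(\cdot)$ and $O(\cdot)$ have the same uniformity. \emph{No relation between $d$ and $\ep$ is ever assumed.}

\subsection{The Bergman kernel}

We multiply the $L^2$ product by $d^n$, which does not change the law of $Z(s)$. The covariance of $s$ is then the Bergman kernel $\Pi_d$ of $H^0(X,F)$ for the measure $\nu=\pi^{-n}\vol$.

An \emph{adapted chart} at $x\in X$ consists of K\"ahler normal coordinates at $x$, dilated by $\sqrt{\pi d}$, and of the holomorphic frame of $F$ induced by normal frames of $E$ and $L$ at $x$. In such a chart a section $s$ is a holomorphic map $f$ with values in $\C^r$, and $s(x)$, $\nabla s(x)$, $\nabla^{1,0}\nabla s(x)$ are $f(0)$, $Df(0)$, $D^2f(0)$. As $d\to\infty$, $g_d$ tends to the Euclidean metric and $h_d$ to $e^{-|z|^2}\mathrm{Id}$, smoothly on compact sets and uniformly in $x$. In particular the Cauchy and mean value inequalities hold on balls of fixed radius with uniform constants.

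\begin{theorem}[\cite{DLM} and {\cite[Theorem 0.1]{MM}}]\label{bergman}
As $d\to\infty$, the covariance $\Ee[f(z)f(w)^*]$ in an adapted chart tends to $e^{\langle z,w\rangle}\mathrm{Id}$, uniformly on compact sets and in $x$. Moreover, for $d$ large,
$$\forall x,y\in X,\quad|\Pi_d(x,y)|\leq Ce^{-c\dist(x,y)}.$$
\end{theorem}

By the Cauchy inequalities, both assertions extend to derivatives.

\subsection{White noise and upper bounds for the norms}

Let $W$ be a complex Gaussian white noise on $L^2(X,F;\nu)$, and $(S_i)_i$ an orthonormal basis of $H^0(X,F)$. For a Borel set $U\subset X$, let
$$s_U=\sum_i\langle W,\mathbf 1_US_i\rangle S_i\in H^0(X,F).$$
Then $s=s_X$ has law $\mu_d$, and $s_U$ is additive in $U$. It depends only on $W_{|U}$, and the restrictions of $W$ to disjoint sets are independent. Truncating a white noise is a standard device in the percolation of Gaussian fields~\cite{MV}; see also~\cite{NSV} for the almost independence of Gaussian entire functions. We write $\Pp$ for the underlying probability, and
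$$\|s\|_x=\sup_{B(x,4)}|s|.$$

\begin{lemma}\label{tail}
For $d$ large, any $x\in X$, any non-empty Borel set $U$ and any $\lambda>0$,
$$\Pp\left[\|s_U\|_x>\lambda\right]\leq2\exp\left(-c\lambda^2e^{c\dist(x,U)}\right).$$
In particular each moment of $\|s\|_x$ is bounded uniformly in $d$ and $x$.
\end{lemma}

\begin{proof}
By the mean value inequality, $\|s_U\|_x^2\leq CI$, where $I=\int_{B(x,5)}|s_U|^2d\nu$. Since $\Ee|s_U(y)|^2=\int_U|\Pi_d(y,\cdot)|^2d\nu$, Theorem~\ref{bergman} gives $\Ee I\leq Ce^{-c\dist(x,U)}$. Now $I=\sum_j\lambda_j|\xi_j|^2$, with $\lambda_j\geq0$ and independent standard complex Gaussians $\xi_j$. Unless $I=0$,
$$\Ee\, e^{I/(2\Ee I)}=\prod_j\Big(1-\frac{\lambda_j}{2\Ee I}\Big)^{-1}\leq2,$$
and Markov's inequality concludes.
\end{proof}

\subsection{Local graphs and quadrics}

\begin{lemma}\label{graph}
For $d$ large, any transverse section $s$ and any $y\in Z(s)$,
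$$\rho(Z(s),y)\geq c\,\frac{\min_{|u|=1}|\langle\nabla s(y),u\rangle|}{\sup_{B(y,1)}|s|}.$$
Similarly, $\rho(Q_H,z)\geq c|Hz|/\|H\|$ for any $z\in Q_H$.
\end{lemma}

\begin{proof}
Let $\theta\leq C$ be the quotient on the right. In an adapted chart at $y$, let $B=Df(0)$ and $\tilde f(\zeta)=\theta^{-1}(BB^*)^{-1/2}f(\theta\zeta)$. The rows of $D\tilde f(0)$ are orthonormal, and $\|D^2\tilde f\|\leq C$ on a ball of fixed radius. By the implicit function theorem, in a neighbourhood of $0$ of fixed size, $Z(\tilde f)$ is the graph of a holomorphic map over a ball, with uniformly bounded derivatives. The coefficients of $\theta^{-2}g_d$ also have bounded derivatives in $\zeta$. For this metric, the curvature at $y$ is therefore bounded, and $\exp_y$ embeds a ball of fixed radius into the graph, which is contractible. This proves the bound for each choice of $\rho$. The proof for $Q_H$ is the same, with $\theta=|Hz|/\|H\|$.
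\end{proof}

In suitable linear coordinates $Q_H=\{\sum w_i^2=1\}$. Let $\Sigma\subset Q_H$ be the real unit sphere in these coordinates. Recall that $Q_H$ is diffeomorphic to $T\Sigma$.

\begin{lemma}\label{convergence}
Let $Q=Q_H$, and let $(Y_j,g_j)$ be complete Riemannian manifolds of dimension $2m$. Let $\phi_j$ be embeddings into $Y_j$ of open sets exhausting $Q$, such that $\phi_j^*g_j$ converges smoothly on compact sets to the metric of $Q$, and $[\phi_j(\Sigma)]\neq0$ in $H_m(Y_j,\R)$. If $q_j\to q$ in $Q$, then $\rho(Y_j,\phi_j(q_j))\to\rho(Q,q)$.
\end{lemma}

\begin{proof}
Since $Q$ is complete, for any $R$ the ball $B(\phi_j(q_j),R)$ lies in the image of a fixed compact set for $j$ large, and the distances converge uniformly on compact sets. The case of $\curv$ is clear.

For $\inj$ the statement is classical~\cite{Ehr}, and we recall the argument. If $R<\inj(Q,q)$, then $\exp_q$ embeds the closed ball of radius $R$. This is a $C^1$-open condition, so $\liminf\inj(Y_j,\phi_j(q_j))\geq R$. If $R<\limsup\inj(Y_j,\phi_j(q_j))$, then every geodesic of length $R$ from $q$ is a limit of minimizing geodesics. It is therefore minimizing, and $\inj(Q,q)\geq R$.

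For the systoles, exhaust $Q$ by disc bundles $\Omega$ over $\Sigma$. An $m$-cycle of $\Omega$ is homologous in $\Omega$ to a multiple of $\Sigma$. Hence it is non-zero in $H_m(Q,\R)$ if and only if its image is non-zero in $H_m(Y_j,\R)$. When $m=1$, the same holds for loops and free homotopy. At bounded distance from the base points the competitors are thus the same in $Q$ and in $Y_j$, and their diameters and lengths converge uniformly.
\end{proof}

\begin{corollary}\label{finite}
The function $H\mapsto\rho(Q_H)$ is positive, finite and continuous on invertible symmetric matrices. Moreover $0<c_\rho<\infty$.
\end{corollary}

\begin{proof}
It is finite because $Q_H$ retracts onto $\Sigma$ and is not flat. By Lemma~\ref{graph}, $\rho(Q_H,z)\to\infty$ as $|z|\to\infty$, locally uniformly in $H$, so continuity follows from Lemma~\ref{convergence}. Let $\sigma$ be the least singular value of $H$. On $Q_H$ we have $1\leq|z||Hz|\leq|Hz|^2/\sigma$. Hence $\rho(Q_H)\geq c\sqrt\sigma/\|H\|$, and $|\det H|^2\rho(Q_H)^{-4}\leq C\|H\|^{2m+4}$.
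\end{proof}

\subsection{Pinches and necks}

Let $\mathcal P\to X$ be the bundle of lines in $F$, of complex dimension $N=n+r-1$. Its metric is defined by $g_d$, by the Chern connection, and by the Fubini--Study metric of the fibres, of volume $\pi^{r-1}/(r-1)!$. For a section $s$ and a point $p=(y,[u])\in\mathcal P$ with $|u|=1$, we split the jet of $s$ at $y$ along $\C u\oplus u^\perp$:
$$s=vu+b,\qquad\nabla s=a\otimes u+A,\qquad H=\langle\nabla^{1,0}\nabla s,u\rangle.$$
In orthonormal bases, $A$ is an $(r-1)\times n$ matrix and $H$ is a symmetric $n\times n$ matrix. When $r=1$, we have $\mathcal P=X$, and $b$ and $A$ are absent. Set
$$\Psi=(a,b),\qquad J=\left|\det\begin{pmatrix}H&A^T\\A&0\end{pmatrix}\right|.$$
If $J\neq0$, then $A$ is onto, $H'=H_{|\ker A}$ is a non-degenerate form in $m+1$ variables, and
\begin{equation}\label{J}
J=\det(AA^*)\,|\det H'|.
\end{equation}
Note that $\Psi$ is a section of a Hermitian bundle of rank $N$ over $\mathcal P$. If $y$ moves with velocity $z$ and $u$ with covariant velocity $\xi\in u^\perp$, then
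\begin{equation}\label{derivative}
\nabla v=a(z)+\langle b,\xi\rangle,\qquad\nabla\Psi=(Hz+A^T\bar\xi,\ Az)+O\big(|s(y)|\,|(z,\xi)|\big).
\end{equation}
The error consists of the term $-v\xi$ and of the curvature term $\nabla^{0,1}\nabla s$. If $|s|\leq T$ on $B(y,1)$, it follows from this and from the Cauchy inequalities that over $B(y,1/2)$,
\begin{equation}\label{bounds}
|\nabla v|\leq|\Psi|,\qquad|\nabla\Psi|+|\nabla^2\Psi|\leq CT,\qquad J\text{ is }CT^N\text{-Lipschitz}.
\end{equation}

\begin{definition}
The point $p=(y,[u])$ is a \emph{$T$-pinch} of $s$ if $|v|\leq T\ep^2$ and $|\Psi|\leq T\ep$. It is a \emph{neck} of $s$ if $\Psi=0$, $\nabla\Psi$ is invertible and $J\neq0$. The \emph{width} of a neck is
$$\ell=\sqrt{2|v|}\,\rho(Q_{H'}).$$
A neck is \emph{$M$-regular} if $J\geq1/M$, $\sup_{B(y,1)}|s|\leq M$ and $\ep^2/M\leq|v|\leq M\ep^2$.
\end{definition}

\begin{lemma}\label{pinch}
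Eventually, the following holds.
\begin{enumerate}
\item If $s'$ is transverse, $\|s-s'\|_x\leq2\ep^3$, and $y'\in Z(s')\cap\bar B(x,1)$ satisfies $\rho(Z(s'),y')<\ep$, then $s$ has a $C(1+\|s\|_x)$-pinch over $y'$.
\item If $p$ is a $T$-pinch over $y$ and $|s|\leq T$ on $B(y,1)$, then the ball $B(p,\ep)\subset\mathcal P$, whose volume is at least $c\ep^{2N}$, consists of $CT$-pinches.
\item For fixed $M$, two distinct $M$-regular necks lie over points at distance at least $\delta(M)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), Lemma~\ref{graph} gives a unit vector $u$ with $|\langle\nabla s'(y'),u\rangle|\leq C\|s'\|_x\ep$. Moreover $s'(y')=0$, and the $1$-jets of $s$ and $s'$ at $y'$ differ by $O(\ep^3)$. Assertion (2) follows by integrating~\eqref{bounds}, first for $\Psi$ and then for $v$.

For (3), let $p=(y,[u])$ and $p'=(y',[u'])$ be $M$-regular necks with $\delta=\dist(y,y')<1/2$. After parallel transport of $u'$ to $y$, we have $|\langle\nabla s(y),u'\rangle|\leq CM\delta$. At $p$ we have $a=0$, and by~\eqref{J} the singular values of $A$ are at least $c(M)$. Hence the component of $u'$ in $u^\perp$ has norm at most $C(M)\delta$, and $\dist(p,p')\leq C(M)\delta$. But by~\eqref{derivative} and~\eqref{bounds}, $p$ is the only zero of $\Psi$ in a ball of radius $c(M)$.
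\end{proof}

\begin{proposition}\label{blowup}
Fix $M\geq1$ and $\eta>0$. Eventually, if $s$ has an $M$-regular neck of width $\ell$ over $y$, and if $s'$ is a transverse section with $|s-s'|\leq2\ep^3$ on $B(y,1)$, then:
\begin{enumerate}
\item some $y'\in Z(s')$ with $\dist(y,y')\leq\sqrt\ep$ satisfies $\rho(Z(s'),y')\leq(1+\eta)\ell$;
\item every $y'\in Z(s')$ with $\dist(y,y')\leq M\ep$ satisfies $\rho(Z(s'),y')\geq(1-\eta)\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a sequence of counterexamples with $d\to\infty$ and $\ep\to0$. Take an adapted chart at $y$ in which $u$ is the last vector of the frame, and let $(f_1,\dots,f_r)$ represent $s'$. Along a subsequence, $A\to A_0$, $H\to H_0$ and $v/\ep^2\to v_0\neq0$, where $A_0$ is onto and $H_0'=H_{0|\ker A_0}$ is non-degenerate. Since $a=0$ and $b=0$, Taylor's formula gives, uniformly on compact subsets of $\C^n$,
$$\Phi(\zeta):=\Big(\frac{f_1(\ep\zeta)}\ep,\dots,\frac{f_{r-1}(\ep\zeta)}\ep,\frac{f_r(\ep\zeta)}{\ep^2}\Big)\longrightarrow\Phi_0(\zeta):=\Big(A_0\zeta,\ v_0+\frac12\zeta^TH_0\zeta\Big).$$
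The map $\Phi_0$ vanishes transversally along a quadric $Q$ isometric to $\sqrt{2|v_0|}\,Q_{H_0'}$. By Corollary~\ref{finite}, $\ell/\ep\to\rho(Q)\in(0,\infty)$. The implicit function theorem provides embeddings $\phi$ of larger and larger open subsets of $Q$ into $Z(\Phi)$. They converge smoothly to the inclusion, and their images cover the part of $Z(\Phi)$ in any fixed ball. We view them as embeddings into $(Z(s'),\ep^{-2}g_d)$. The pulled back metrics converge to that of $Q$.

We claim that $\phi(\Sigma)$ is non-zero in $H_m(Z(s'),\R)$. By Theorem~\ref{bergman}, applied to the bundle $K_X\otimes\det F=(K_X\otimes\det E)\otimes L^{rd}$, its Bergman kernel at $y$ is a non-zero global section $\sigma$ with $\sup_X|\sigma|\leq C|\sigma(y)|$. After normalization, $\sigma$ is given in our chart by a uniformly bounded holomorphic function on the unit ball, equal to $1$ at the origin. By adjunction, $\sigma$ defines a holomorphic $m$-form on the whole of $Z(s')$, which is closed. In the chart this form is
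$$\frac{\sigma(z)\,dz_1\wedge\dots\wedge dz_n}{df_1\wedge\dots\wedge df_r}=\ep^{m-1}\,\frac{\sigma(\ep\zeta)\,d\zeta_1\wedge\dots\wedge d\zeta_n}{d\Phi_1\wedge\dots\wedge d\Phi_r}.$$
Its period on $\phi(\Sigma)$, divided by $\ep^{m-1}$, converges to the period on $\Sigma$ of the corresponding form for $\Phi_0$. In coordinates of $\ker A_0$ where $Q=\{\sum w_i^2=1\}$, the latter form is a non-zero multiple of $dw_1\wedge\dots\wedge dw_{m+1}/d(\sum w_i^2)$. Up to sign, this restricts to half the volume form of $\Sigma$. The claim follows.

We can now apply Lemma~\ref{convergence}. For (1), take $y'=\phi(q)$, where $\rho(Q,q)<(1+\eta)\rho(Q)$. For (2), the points $y'$ are images of points of a compact subset of $Q$, which converge after extraction, and $\rho(Q,q)\geq\rho(Q)$ for all $q$. In both cases we contradict the choice of the sequence.
\end{proof}

\section{Proofs of the probabilistic theorems}

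\subsection{Counting the necks}

Fix $p\in\mathcal P$ over $B(x,2)$. By Theorem~\ref{bergman}, the covariance of the Gaussian vector $(v,a,b,A,H)$ converges, uniformly in $p$, to a non-degenerate limit. In the limit the entries are independent, apart from the symmetry of $H$. They have variance $1$, except the diagonal entries of $H$, which have variance $2$. By Gaussian regression,
\begin{equation}\label{regression}
s=s^0+\Gamma(v,\Psi),\qquad\|\Gamma(v,\Psi)\|_x\leq C|(v,\Psi)|,
\end{equation}
where $\Gamma$ is a deterministic linear map and $s^0$ is independent of $(v,\Psi)$. The moments of $\|s^0\|_x$ are uniformly bounded by Lemma~\ref{tail}. The pair $(A,H)$ of $s^0$ has the same limit law as that of $s$.

\begin{lemma}\label{rice}
Let $U\subset X$ be any Borel set.
\begin{enumerate}
\item For $0<\beta\leq1$, the expected number of necks over $U$ with $|v|\leq\beta\ep^2$ is eventually at most $C\beta^2\ep^4\vol U$.
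\item Fix $\lambda,\eta>0$, and then $M$ large enough. Eventually, the expected number of $M$-regular necks over $U$ of width at most $\lambda\ep$ differs from $\kappa\lambda^4\ep^4\vol U$ by at most $\eta\ep^4\vol U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Kac--Rice formula~\cite{AW}, which here is the coarea formula on the finite-dimensional manifold $\{(s,p),\ \Psi=0\}$. For any Borel weight $\chi(s,p)\geq0$, the expected sum of $\chi$ over the non-degenerate zeros of $\Psi$ above $U$ equals
$$\int_{\mathcal P_{|U}}\varphi_p(0)\,\Ee\big[\chi\,|{\det}_\R\nabla\Psi|\ \big|\ \Psi(p)=0\big]\,dp.$$
Here $\varphi_p$ is the density of $\Psi(p)$, so that $\varphi_p(0)\to\pi^{-N}$. The conditional density of $v$ is bounded, so (1) follows from~\eqref{regression}. In the same way, by Markov's inequality for $\|s^0\|_y$, the necks with $|v|\leq M\ep^2$ and $\sup_{B(y,1)}|s|>M$ contribute at most $CM^2\ep^4M^{-3}\vol U$. For $M$ large, we may thus ignore the condition on $\sup|s|$ in (2).

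The remaining conditions involve only $(v,A,H)$. Put $v=\ep^2w$. By~\eqref{derivative}, $|\det_\R\nabla\Psi|$ differs from $J^2$ by at most $C(M)\ep^2(1+\|A\|+\|H\|)^{2N}$. By dominated convergence of the Gaussian densities, the integrand divided by $\ep^4$ tends, uniformly in $p$, to
$$\pi^{-N}\,\Ee\Big[J^2\,\mathbf 1_{J\geq1/M}\ \frac1\pi\area\Big\{w\in\C,\ \frac1M\leq|w|\leq M,\ 2|w|\rho(Q_{H'})^2\leq\lambda^2\Big\}\Big],$$
where $(A,H)$ has the limit law. As $M\to\infty$, this increases to $\frac14\pi^{-N}\lambda^4\,\Ee[J^2\rho(Q_{H'})^{-4}]$.

Given $A$, the form $H'$ has the law of $G$, by unitary invariance. By Gram--Schmidt, $\det(AA^*)$ is a product of independent Gamma variables with parameters $m+2,\dots,n$, so that
$$\Ee\det(AA^*)^2=\prod_{j=m+2}^nj(j+1)=\frac{n!\,(n+1)!}{(m+1)!\,(m+2)!}.$$
Using~\eqref{J} and multiplying by the volume $\pi^{r-1}/(r-1)!$ of the fibres, we obtain $\kappa\lambda^4$.
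\end{proof}

The next lemma shows that all the other ways for $\rho$ to be small are negligible.

\begin{lemma}\label{regular}
Fix $\eta>0$, and then $M$ large enough. Eventually, for any $x\in X$, the following holds outside an event of probability at most $\eta\ep^4$. For any $s'$ and $y'$ as in Lemma~\ref{pinch}(1), $s$ has an $M$-regular neck over a point at distance at most $M\ep$ from $y'$.
\end{lemma}

\begin{proof}
Let $T=1+\|s\|_x$. By Lemma~\ref{pinch}, there is a point $p'$ over $y'$ such that $B(p',\ep)$ consists of $C_1T$-pinches, for some constant $C_1$. Let $M_0$ be a large number. Call a point $p$ over $B(x,2)$ \emph{degenerate} if it is a $C_1T$-pinch, and if $T>M_0$ or $J(p)<2/M_0$.

Fix $p$, use~\eqref{regression} and set $T^0=1+\|s^0\|_x$. If $p$ is degenerate, then $\|s-s^0\|_x\leq CT\ep$, so that eventually $T\leq2T^0$. Therefore $|v|\leq2C_1T^0\ep^2$, $|\Psi|\leq2C_1T^0\ep$, and the event
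$$\mathcal E=\{T^0>M_0/2\}\cup\{J(s^0,p)<3/M_0\}$$
occurs. Since $(v,\Psi)\in\C\times\C^N$ has a bounded density and is independent of $s^0$,
$$\Pp[p\text{ is degenerate}]\leq C\ep^{2N+4}\,\Ee\big[(T^0)^{2N+2}\mathbf 1_{\mathcal E}\big]\leq C\ep^{2N+4}\,\Pp[\mathcal E]^{1/2}.$$
For the limit law, $J>0$ almost surely. Hence $\Pp[\mathcal E]$ is as small as we wish, uniformly in $p$, if $M_0$ and then $d$ are large.

If $T>M_0$ or $J(p')<1/M_0$, then by~\eqref{bounds} the whole ball $B(p',\ep)$ is degenerate, so the degenerate points fill a volume at least $c\ep^{2N}$. By Fubini's theorem and Markov's inequality, we can fix $M_0$ such that the latter event has probability at most $\eta\ep^4/2$.

Outside this event, $T\leq M_0$ and $J(p')\geq1/M_0$. By~\eqref{derivative}, the inverse of $\nabla\Psi(p')$ has norm at most $C(M_0)$. By~\eqref{bounds} and the inverse function theorem, there is a neck at distance at most $C(M_0)\ep$ from $p'$, at which $J\geq1/(2M_0)$ and $|v|\leq C(M_0)\ep^2$. For $M$ large, this neck is $M$-regular unless $|v|<\ep^2/M$. By Lemma~\ref{rice}(1), such a neck exists over $B(x,2)$ with probability at most $CM^{-2}\ep^4\leq\eta\ep^4/2$.
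\end{proof}

\begin{lemma}\label{two}
Fix $\delta>0$. Eventually, for any $x,x'\in X$ and $T\geq1$, the following event has probability at most $C(\delta)T^{4N+4}\ep^8$: the section $s$ has $T$-pinches over some $y\in B(x,2)$ and $y'\in B(x',2)$ with $\dist(y,y')\geq\delta$, and $|s|\leq T$ on $B(y,1)\cup B(y',1)$.

In particular, for fixed $M$, there are two distinct $M$-regular necks over $B(x,2)\cup B(x',2)$ with probability at most $C(M)\ep^8$.
\end{lemma}

\begin{proof}
For $d$ large, the $1$-jets of $s$ at two points at distance at least $\delta/2$ have a joint covariance bounded below by $c(\delta)$. At distances larger than a constant, this follows from the decay in Theorem~\ref{bergman}. At bounded distances it follows from the convergence, because the limit field $\sum_\alpha\xi_\alpha z^\alpha/\sqrt{\alpha!}$ has non-degenerate jets at two distinct points, by polynomial interpolation.

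Two given points of $\mathcal P$ over such a pair are thus both $CT$-pinches with probability at most $C(\delta)(T^{2N+2}\ep^{2N+4})^2$. On the event of the statement, the pairs of this kind over $B(x,3)\times B(x',3)$ fill a volume at least $c\ep^{4N}$, by Lemma~\ref{pinch}(2). Markov's inequality gives the first assertion. The second one follows by Lemma~\ref{pinch}(3).
\end{proof}

\subsection{Estimates in a cell}

Let $\Lambda\subset X$ be a maximal $1$-separated set, and $(D_x)_{x\in\Lambda}$ its Voronoi partition, with ties broken by an order on $\Lambda$. Then $B(x,1/2)\subset D_x\subset\bar B(x,1)$ and $|\Lambda|\leq CV$. A ball of radius $R\geq1$ contains at most $CR^{2n}$ points of $\Lambda$.

Let $\mathcal S_x$ be the set of transverse sections $s$ such that $\rho(Z(s),y)<\ep$ for some $y\in Z(s)\cap D_x$. For a transverse section,
\begin{equation}\label{event}
\rho(Z(s))\geq\ep\iff\forall x\in\Lambda,\ s\notin\mathcal S_x.
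\end{equation}
We need versions of $\mathcal S_x$ which are stable under perturbation. For $\delta>0$, define the open set and the closed set
\begin{align*}
\mathcal S_x^+(\delta)&=\{s,\ \text{some transverse }s'\text{ with }\|s-s'\|_x<\delta\text{ lies in }\mathcal S_x\},\\
\mathcal S_x^-(\delta)&=\{s,\ \text{every transverse }s'\text{ with }\|s-s'\|_x<\delta\text{ lies in }\mathcal S_x\}.
\end{align*}

\begin{proposition}\label{cell}
Uniformly in $x\neq x'\in\Lambda$:
\begin{enumerate}
\item $\mu_d[\mathcal S_x^\pm(2\ep^3)]=(\kappa+o(1))\,\ep^4\vol D_x$;
\item $\mu_d[\mathcal S_x\cap\mathcal S_{x'}]=o(\ep^4)$, and this probability is $O(\ep^5)$ if $\dist(x,x')\geq3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D_x^+$ be the closed $\sqrt\ep$-neighbourhood of $D_x$, and $D_x^-=X\setminus\bigcup_{x'\neq x}D_{x'}^+$. On $D_x^+\cap D_{x'}^+$, the distances to $x$ and to $x'$ differ by at most $2\sqrt\ep$. In an adapted chart, this set therefore lies in a Euclidean slab of width $o(1)$. Hence $\vol(D_x^+\cap D_{x'}^+)=o(1)$ and $\vol D_x^\pm=\vol D_x+o(1)$. Fix $\eta\in(0,1/2)$, and then $M$ large.

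Let $s\in\mathcal S_x^+(2\ep^3)$ lie outside the event of Lemma~\ref{regular}. By that lemma and Proposition~\ref{blowup}(2), $s$ has an $M$-regular neck over $D_x^+$ of width at most $\ep/(1-\eta)$. By Lemma~\ref{rice},
$$\mu_d[\mathcal S_x^+(2\ep^3)]\leq\big(\kappa(1-\eta)^{-4}+\eta\big)\ep^4\vol D_x^++\eta\ep^4.$$
Conversely, let $\mathcal N$ be the number of $M$-regular necks over $D_x^-$ of width at most $(1-\eta)\ep$. If $\mathcal N\geq1$, then $s\in\mathcal S_x^-(2\ep^3)$ by Proposition~\ref{blowup}(1). We have $\mathcal N\leq C(M)$ by Lemma~\ref{pinch}(3). Hence, by Lemmas~\ref{rice} and~\ref{two},
$$\mu_d[\mathcal S_x^-(2\ep^3)]\geq\Ee\mathcal N-C(M)\Pp[\mathcal N\geq2]\geq\big(\kappa(1-\eta)^4-\eta\big)\ep^4\vol D_x^--C(M)\ep^8.$$
Since $\mathcal S_x^-(2\ep^3)\subset\mathcal S_x^+(2\ep^3)$ and $\eta$ is arbitrary, (1) follows.

Let now $s\in\mathcal S_x\cap\mathcal S_{x'}$. Outside an event of probability $2\eta\ep^4$, $s$ has an $M$-regular neck over $D_x^+$ and one over $D_{x'}^+$. Two distinct necks occur with probability at most $C(M)\ep^8$. If the two coincide, this neck lies over $D_x^+\cap D_{x'}^+$ and has width at most $\ep/(1-\eta)$, which has probability $o(\ep^4)$ by Lemma~\ref{rice}. This proves the first part of (2).

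Finally, assume that $\dist(x,x')\geq3$. By Lemma~\ref{tail}, $\|s\|_x$ and $\|s\|_{x'}$ are at most $|\log\ep|$ outside an event of probability $O(\ep^5)$. We conclude by Lemma~\ref{pinch}(1) and Lemma~\ref{two}, with $\delta=1$ and $T=C|\log\ep|$.
\end{proof}

\subsection{From the cells to the whole manifold}

Let $(\mathcal A_i)_i$ be a finite family of events, where $\mathcal A_i$ depends only on the restriction of $W$ to a set $U_i$, called its support. Write $i\sim j$ if $i\neq j$ and $U_i\cap U_j\neq\emptyset$. We use the following two inequalities.

\begin{theorem}[Lov\'asz local lemma, {\cite[Lemma 5.1.1]{AS}}]\label{lll}
If $w_i\in[0,1)$ satisfy $\Pp[\mathcal A_i]\leq w_i\prod_{j\sim i}(1-w_j)$ for all $i$, then no $\mathcal A_i$ occurs with probability at least $\prod_i(1-w_i)$.
\end{theorem}

\begin{theorem}[Suen's inequality, {\cite[Theorem 2]{Janson}}]\label{suen}
No $\mathcal A_i$ occurs with probability at most $\exp(-\mu+\Delta e^{2\delta})$, where
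$$\mu=\sum_i\Pp[\mathcal A_i],\qquad\Delta=\sum_{\{i,j\},\ i\sim j}\Pp[\mathcal A_i\cap\mathcal A_j],\qquad\delta=\max_i\sum_{j\sim i}\Pp[\mathcal A_j].$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Corollary~\ref{finite}, it remains to prove that
$$\log\Pp[\rho(Z(s))\geq\ep]=-(\kappa+o(1))V\ep^4.$$

\emph{Localization.} Let $R=\lceil(\log\ep)^2\rceil$. For $x\in\Lambda$ and any integer $k\geq R$, define
$$\mathcal A_x^\pm=\big\{s_{B(x,R)}\in\mathcal S_x^\pm(\ep^3)\big\},\qquad
\mathcal B_{x,k}=\big\{\|s_{B(x,k+1)\setminus B(x,k)}\|_x>\ep^3k^{-2}\big\}.$$
These events have supports $B(x,R)$ and $B(x,k+1)$ respectively. We discard the values of $k$ larger than $\diam X$, for which $\mathcal B_{x,k}$ is empty. Since $\ep\geq e^{-\sqrt k}$, Lemma~\ref{tail} eventually gives
\begin{equation}\label{doubly}
\Pp[\mathcal B_{x,k}]\leq2\exp(-c\ep^6k^{-4}e^{ck})\leq\exp(-e^{c_0k})
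\end{equation}
for some constant $c_0>0$. In particular $\sum_k\Pp[\mathcal B_{x,k}]=O(\ep^5)$. Fix $x$, and assume that $s$ is transverse and that no $\mathcal B_{x,k}$ occurs. Then $\|s-s_{B(x,R)}\|_x<\ep^3$, so that
\begin{equation}\label{chain}
s\in\mathcal S_x^-(2\ep^3)\ \Rightarrow\ \mathcal A_x^-\ \Rightarrow\ s\in\mathcal S_x\ \Rightarrow\ \mathcal A_x^+\ \Rightarrow\ s\in\mathcal S_x^+(2\ep^3).
\end{equation}
By Proposition~\ref{cell}, we deduce that
\begin{equation}\label{onepoint}
\Pp[\mathcal A_x^\pm]=(\kappa+o(1))\ep^4\vol D_x
\end{equation}
and
\begin{equation}\label{twopoint}
\sum_{x'\in\Lambda,\ 0<\dist(x,x')\leq2R}\Pp[\mathcal A_x^-\cap\mathcal A_{x'}^-]=o(\ep^4)+O(R^{2n}\ep^5)=o(\ep^4).
\end{equation}

\emph{Lower bound.} We apply Theorem~\ref{lll} to the events $\mathcal A_x^+$, with weights $(1+\ep)\Pp[\mathcal A_x^+]$, together with the events $\mathcal B_{x,k}$, with weights $\ep^5e^{-k}$. The events whose support meets a given ball of radius $R'\geq R$ have total weight at most
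$$C\ep^4R'^{2n}+C\sum_k\ep^5e^{-k}(R'+k)^{2n}\leq C\ep^4R'^{2n}.$$
The corresponding product of the $1-w_j$ is thus at least $\exp(-C\ep^4R'^{2n})$. The hypothesis of Theorem~\ref{lll} follows from the inequalities
$$1\leq(1+\ep)e^{-C\ep^4R^{2n}}\qquad\text{and}\qquad\forall k\geq R,\quad\exp(-e^{c_0k})\leq\ep^5e^{-k}e^{-Ck^{2n}},$$
which both hold eventually. By~\eqref{event} and~\eqref{chain}, if none of these events occurs, then almost surely $\rho(Z(s))\geq\ep$. Each weight is $o(1)$, and by~\eqref{onepoint} their sum is $(\kappa+o(1))V\ep^4$. Hence
$$\log\Pp[\rho(Z(s))\geq\ep]\geq-(\kappa+o(1))V\ep^4.$$

\emph{Upper bound.} Let $Y=\sum_x\mathbf 1_{\mathcal A_x^-}$ and $Y'=\sum_{x,k}\mathbf 1_{\mathcal B_{x,k}}$. By~\eqref{event} and~\eqref{chain}, $\rho(Z(s))\geq\ep$ implies $Y\leq Y'$. Fix $\beta>0$ and conjugate exponents $\alpha,\alpha'>1$. By H\"older's inequality,
\begin{equation}\label{holder}
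\Pp[\rho(Z(s))\geq\ep]\leq\Ee\,e^{\beta(Y'-Y)}\leq\big(\Ee\,e^{-\alpha\beta Y}\big)^{1/\alpha}\big(\Ee\,e^{\alpha'\beta Y'}\big)^{1/\alpha'}.
\end{equation}
Retain each $x\in\Lambda$ independently with probability $1-e^{-\alpha\beta}$. Then $\Ee\,e^{-\alpha\beta Y}$ is the probability that none of the events $\mathcal A_x^-\cap\{x\text{ is retained}\}$ occurs. These events have the same dependency graph as the $\mathcal A_x^-$, so Theorem~\ref{suen} applies to them. Here $\delta=O(R^{2n}\ep^4)$, and $\Delta=o(V\ep^4)$ by~\eqref{twopoint}. Thus
\begin{equation}\label{first}
\log\Ee\,e^{-\alpha\beta Y}\leq-\big((1-e^{-\alpha\beta})\kappa+o(1)\big)V\ep^4.
\end{equation}
For each $k$, split $\Lambda$ into $\chi_k\leq Ck^{2n}$ classes, each of them $(2k+2)$-separated. Within a class the events $\mathcal B_{x,k}$ are independent. Apply H\"older's inequality to all the pairs formed by a value of $k$ and a class, with exponents $k^2\chi_k$. The inverses of these exponents have sum at most $1$. With $\theta=\alpha'\beta$, we obtain from~\eqref{doubly}
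$$\log\Ee\,e^{\theta Y'}\leq\sum_{k,x}\frac{\log\big(1+e^{\theta k^2\chi_k}\Pp[\mathcal B_{x,k}]\big)}{k^2\chi_k}\leq CV\sum_{k\geq R}\exp\big(C\theta k^{2n+2}-e^{c_0k}\big)=O(V\ep^5).$$
We insert this and~\eqref{first} in~\eqref{holder}. Since $\alpha$ can be chosen arbitrarily close to $1$ and $\beta$ arbitrarily large, the upper bound follows.
\end{proof}

\subsection{The constants for curves}

\begin{proof}[Proof of Theorems~\ref{S2} and~\ref{K2}]
The last assertion of Theorem~\ref{S2} is a case of Theorem~\ref{deterministic}. For the other assertions we compute~\eqref{constant}, which for plane curves reads $c_\rho=\frac{\pi^2}8\Ee[|\det G|^2\rho(Q_G)^{-4}]$.

By the Takagi decomposition, $Q_G$ is isometric to the conic $\{\sigma_1z_1^2+\sigma_2z_2^2=1\}$, where $\sigma_1\geq\sigma_2$ are the singular values of $G$. The variables $x_i=\sigma_i^2$ have density $\frac14(x_1-x_2)e^{-(x_1+x_2)/2}$ on $\{x_1>x_2>0\}$. Setting $\theta=x_2/x_1$ and integrating in $x_1$, we get for any function $\psi\geq0$
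\begin{equation}\label{takagi}
\Ee\big[x_1^3\psi(\theta)\big]=1920\int_0^1\frac{(1-\theta)\psi(\theta)}{(1+\theta)^6}\,d\theta.
\end{equation}
The conic is a cylinder, and by the Gauss equation its curvature is
$$K=-\frac{2\sigma_1^2\sigma_2^2}{(\sigma_1^2|z_1|^2+\sigma_2^2|z_2|^2)^3}.$$
The minimum of $\sigma_1^2|z_1|^2+\sigma_2^2|z_2|^2$ on the conic is $\sigma_2$, so $\sup|K|=2\sigma_1^2/\sigma_2$. Hence $|\det G|^2\curv(Q_G)^{-4}=4x_1^3$. By~\eqref{takagi}, $\Ee x_1^3=294$, and $c_{\curv}=147\pi^2$.

The real ellipse is the fixed locus of the complex conjugation, hence a closed geodesic. Since $K<0$, it and its multiples minimize the length in their free homotopy classes. Hence $\syst(Q_G)=x_2^{-1/4}\per(\theta^{1/4})$, and
$$|\det G|^2\syst(Q_G)^{-4}=x_1^3\,\theta^2\per(\theta^{1/4})^{-4}.$$
Now~\eqref{takagi} gives the value of $c_{\syst}$.
\end{proof}

\section{Proof of the deterministic bounds}

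The third assertion of Theorem~\ref{deterministic} relies on the following inequality. Its proof combines a local bound for the dimension of a space of sections, in the spirit of DeGeorge and Wallach~\cite{DW}, with the averaging argument of Loewner's inequality for the torus.

\begin{proposition}\label{spinor}
Let $S$ be a compact connected Riemann surface of genus $\mathsf g\geq2$ with a conformal metric $g$. Let $\mathcal M$ be a holomorphic line bundle such that $K_S\otimes\mathcal M^{-2}$ has a non-zero holomorphic section. Then for any $R\geq1$,
$$\dim H^0(S,\mathcal M)\leq\frac{\mathsf g-1}{2\log\cosh(R/2)}+C(R)\,\frac{\area(S,g)}{\syst(S,g)^2},$$
where $C(R)$ depends only on $R$.
\end{proposition}

\begin{proof}
Write $g=e^{2u}g_0$, where $g_0$ has curvature $-1$. In this proof, the distances, the area form $dA$ and the injectivity radius $i(x)$ refer to $g_0$, and $\tilde x$ is a lift of $x$ to the Poincar\'e disc. Fix a non-zero section $\tau$ of $K_S\otimes\mathcal M^{-2}$. For $\sigma\in H^0(S,\mathcal M)$, let $|\sigma|^2$ be the $g_0$-norm of the $1$-form $\sigma^2\tau$. Then $\|\sigma\|^2=\int_S|\sigma|^2dA$ defines a Hermitian norm, and
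$$\dim H^0(S,\mathcal M)=\int_S\mathsf b\,dA,\qquad\text{where }\mathsf b(x)=\max_{\|\sigma\|=1}|\sigma(x)|^2.$$
Place $\tilde x$ at the origin and write $\sigma^2\tau=\varphi(z)dz$, so that $|\sigma|^2=\frac12|\varphi|(1-|z|^2)$. Since $|\varphi|$ is subharmonic,
\begin{equation}\label{mean}
\int_{B(\tilde x,R)}|\sigma|^2dA\geq8\pi\log\cosh(R/2)\,|\sigma(x)|^2.
\end{equation}
The total area is $4\pi(\mathsf g-1)$. Hence the set $\{i>R\}$ contributes to $\int\mathsf b\,dA$ at most the first term of the statement.

Assume now that $i(x)\leq R$. The balls of radius $i(x)$ centered on the orbit of $\tilde x$ are disjoint. Therefore the projection $B(\tilde x,R)\to S$ has multiplicity at most $C(R)i(x)^{-2}$, and~\eqref{mean} gives
\begin{equation}\label{thin}
\mathsf b(x)\leq C(R)\,i(x)^{-2}.
\end{equation}
Let $\gamma_1$ be a deck transformation moving $\tilde x$ by $2i(x)$. It is a translation of some length $l$ along an axis $\mathsf a$, and it belongs to a one-parameter group of isometries $(\gamma_t)_t$. We have $\sinh i(x)=\sinh(l/2)\cosh\dist(\tilde x,\mathsf a)$. For $y\in B(\tilde x,1)$, the path $(\gamma_ty)_{0\leq t\leq1}$ has constant speed
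$$l\cosh\dist(y,\mathsf a)\leq2e\sinh i(x)\leq C(R)\,i(x).$$
It stays in $B(\tilde x,R')$, where $R'=1+2e\sinh R$, and it projects to a non-contractible loop. By the Cauchy--Schwarz inequality,
$$\syst(S,g)^2\leq C(R)\,i(x)^2\int_0^1e^{2u(\gamma_ty)}dt.$$
We average over $y\in B(\tilde x,1)$. Since $\gamma_t$ preserves $dA$, this and~\eqref{thin} give
$$\mathsf b(x)\leq\frac{C(R)}{\syst(S,g)^2}\int_{B(\tilde x,R')}e^{2u}dA.$$
By Fubini's theorem, the integral over $x\in S$ of the last integral equals $\area(S,g)$ times the area of a hyperbolic disc of radius $R'$. This gives the second term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deterministic}]
We return to the metric $g_\omega$, and write $Z=Z(s)$.

(1) We recall the Morse-theoretic argument of Bott~\cite{Bott} and Griffiths~\cite{Gri}. For $d$ large, $F=E\otimes L^d$ is Griffiths positive. At a critical point of $|s|^2$ outside $Z$ we have $\langle\nabla s,s\rangle=0$, so $\ker\nabla s$ has complex dimension at least $m+1$. On this kernel the Levi form of $|s|^2$ is negative definite. Hence the real Hessian has at least $m+1$ negative eigenvalues. This property persists after a small perturbation of $|s|^2$ into a Morse function outside a tubular neighbourhood of $Z$. Up to homotopy, $X$ is thus obtained from $Z$ by attaching cells of dimension at least $m+1$. Consequently $Z$ is connected, $H_k(Z,\R)\to H_k(X,\R)$ is injective for $k<m$, and $\pi_1(Z)\to\pi_1(X)$ is injective if $m\geq2$.

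There is $c>0$ such that any subset of $X$ of diameter less than $2c$ lies in a holomorphic coordinate ball $B$. By the above, a $k$-cycle of $Z\cap B$ bounds in $Z$ if $1\leq k<m$, and a loop of $Z\cap B$ is contractible in $Z$ if $m\geq2$. Since $Z\cap B$ is a Stein manifold of dimension $m$, its homology vanishes in degrees $k>m$, by the Andreotti--Frankel theorem~\cite{AF}. This proves (1).

(2) The class of $Z$ is $c_r(F)=d^r[\omega]^r+O(d^{r-1})$, and $K_Z=(K_X\otimes\det E\otimes L^{rd})_{|Z}$. The mean scalar curvature of $Z$ is therefore
$$4\pi m\,\frac{\int_Zc_1(Z)\wedge\omega^{m-1}}{\int_Z\omega^m}=-4\pi mrd+O(1),$$
so that $\sup|K|\geq cd$.

(3) Here $r=n-1$. By the same formulas, $Z$ has area $O(d^{n-1})$ and genus of order $d^n$. Let $k=\lfloor d/3\rfloor$ and $\mathcal M=L^k_{|Z}$. For $d$ large, $K_X\otimes\det E\otimes L^{rd-2k}$ is globally generated, so $K_Z\otimes\mathcal M^{-2}$ has a non-zero section. By Serre duality and Serre vanishing,
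$$H^{j-1}(X,\Lambda^jE^*\otimes L^{k-jd})=0\qquad\text{for }1\leq j\leq r.$$
The Koszul resolution of the ideal of $Z$ then shows that the restriction $H^0(X,L^k)\to H^0(Z,\mathcal M)$ is injective. Hence $\dim H^0(Z,\mathcal M)\geq cd^n$. Choose $R$, independent of $d$, such that the first term in Proposition~\ref{spinor} is at most $cd^n/2$. We obtain
$$\frac c2\,d^n\leq C\,\frac{d^{n-1}}{\syst(Z)^2},$$
that is, $\syst(Z)\leq C/\sqrt d$. Finally, $2\inj\leq\syst$ on any closed Riemannian manifold.
\end{proof}

\end{document}
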